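\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm,url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\tubes}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\lines}{\mathcal{L}}
\newcommand{\zeros}{\mathcal{Z}}

\begin{document}
\title{A sharp Kakeya estimate for fractal shadings in $\mathbb{R}^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider sets of $\delta$-tubes in $\RR^3$ that satisfy the Wolff axioms, with shadings that are at least $s$-dimensional between every pair of scales. We prove that such shadings overlap with average multiplicity at most $\delta^{-(1-s)-\eps}$. This is sharp for every $0<s\leq 1$. For $s$-dimensional shadings of density $\lambda$, it replaces the factor $\lambda^3$ in the Kakeya maximal estimate by $\lambda^2$. It follows that a set containing an Ahlfors $s$-regular subset of a line in every direction has Hausdorff dimension at least $1+2s$. The case $s=1$ is the theorem of Wang and Zahl, which we do not use. Our only deep input is the planar Furstenberg estimate of Ren and Wang.
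\end{abstract}

\section{Introduction}
Let $0<s\leq 1$. We call a compactly supported probability measure $\mu$ \emph{$s$-diffuse} if for every $\eta>0$ there is a constant $C_\eta$ so that
\begin{equation}\label{diffuseMeasure}
\mu(B(x,r))\leq C_\eta r^{-\eta}(r/R)^s\mu(B(x,R))\qquad\text{for all } x\in\operatorname{supp}\mu,\ 0<r\leq R\leq 1.
\end{equation}
Ahlfors $s$-regular measures are examples. An \emph{$s$-Besicovitch set} is a set that contains, for every direction, the support of an $s$-diffuse measure on a line with that direction. Thus an ordinary Besicovitch set is a $1$-Besicovitch set.

\begin{thm}\label{hausdorffThm}
Every $s$-Besicovitch set in $\RR^3$ has Hausdorff dimension at least $1+2s$.
\end{thm}

For ordinary Besicovitch sets, Katz and Zahl \cite{KZ} obtained the bound $5/2+\eps_0$, and Wang and Zahl \cite{WZ2} obtained the optimal bound $3$. For $s<1$, the Kakeya maximal estimate gives only $3s$. We return to these results in Section \ref{previousSec}.

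Let $\delta$ be a negative power of two. A $\delta$-tube is the $\delta$-neighborhood of a unit line segment. A \emph{shading} $Y(T)$ of a tube $T$ is a non-empty union of dyadic $\delta$-cubes that meet $T$.

\begin{defn}
A set $\tubes$ of $\delta$-tubes in the unit ball satisfies the \emph{Wolff axioms} if, for $\delta\leq a\leq b\leq 1$, every $a\times b\times 2$ rectangular prism contains at most $ab\delta^{-2}$ of the tubes. A shading $Y(T)$ is \emph{$(s,K)$-diffuse} if
\[
|Y(T)\cap B(x,r)|\leq K(r/R)^s\,|Y(T)\cap B(x,R)|\qquad\text{for all } x\in Y(T),\ \delta\leq r\leq R\leq 1.
\]
\end{defn}

We deduce Theorem \ref{hausdorffThm} from the next estimate, which is our main result.

\begin{thm}\label{mainThm}
For all $0<s\leq 1$ and $\eps>0$ there are $\eta,\delta_0>0$ with the following property. Let $\delta\leq\delta_0$, let $\tubes$ be a set of $\delta$-tubes satisfying the Wolff axioms, and let each $T\in\tubes$ have an $(s,\delta^{-\eta})$-diffuse shading. Then
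\begin{equation}\label{mainBound}
\Big|\bigcup_{T\in\tubes}Y(T)\Big|\geq\delta^{1-s+\eps}\sum_{T\in\tubes}|Y(T)|.
\end{equation}
\end{thm}

The exponent $1-s$ is best possible; see Appendix \ref{sharpApp}. If the shadings have density $\lambda=\delta^{1-s}$, then \eqref{mainBound} reads $|\bigcup Y(T)|\geq\delta^\eps\lambda^2\sum|T|$. The proof only uses the weaker hypothesis that each prism contains at most $a^sb^{2-s}\delta^{-2}$ tubes.

\subsection{Previous work}\label{previousSec}
Suppose that $\tubes$ satisfies the Wolff axioms and that $\sum|Y(T)|\geq\lambda$. Wolff \cite{W} showed that $\bigcup Y(T)$ has volume at least $\delta^{1/2+\eps}\lambda^{5/2}$. Following work of Katz, \L{}aba, and Tao \cite{KLT} on Minkowski dimension, Katz and Zahl \cite{KZ} obtained $c\lambda^C\delta^{1/2-\eps_0}$. Wang and Zahl \cite{WZ1,WZ2} then proved the bound $\delta^{\eps}\lambda^{K(\eps)}$; see also \cite{GWZ}. A recent preprint of OpenAI \cite{OAI} on the Kakeya maximal conjecture obtains $\delta^\eps\lambda^3$.

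For arbitrary shadings the power $\lambda^3$ is optimal, since all the shadings can lie in one ball of radius $\lambda$. A stronger estimate must therefore assume something about their spacing. Here are three such assumptions, in increasing order of strength.
\begin{itemize}
\item \textbf{Two-ends shadings.} Wang and Wu \cite{WW} proved the bound $\delta^{1/2+\eps}\lambda^{7/4}$ for direction-separated tubes, which gives dimension $(3+7s)/4$ in Theorem \ref{hausdorffThm}. They conjectured the bound $\delta^\eps\lambda^2$, but Cohen \cite{C} found a counterexample.
\item \textbf{Frostman shadings.} Here the diffuseness inequality is assumed only for $R=1$. The Furstenberg set conjecture in $\RR^3$, as formulated in \cite{WW}, predicts dimension $1+2s$ for a family of about $\delta^{-2}$ tubes satisfying the Wolff axioms. Its planar analogue was proved by Ren and Wang \cite{RW}, building on work of Orponen and Shmerkin \cite{OS1}.
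\item \textbf{Diffuse shadings.} Theorem \ref{mainThm} establishes the predicted bound for this class.
\end{itemize}

We do not prove the Frostman case. Our argument passes to small balls, and the Frostman condition does not survive this. We also do not claim that Theorem \ref{hausdorffThm} is sharp for $s<1$. In the plane, Orponen and Shmerkin \cite{OS2} and Cohen, Shmerkin, Wang, and Zakharov \cite{CSWZ} have shown that shadings which branch at nearly every dyadic scale hardly overlap at all. This suggests the value $2+s$ for exactly Ahlfors regular measures. Their higher-dimensional theorems require non-concentration near Schubert cycles, which fails for the projections that arise in the Kakeya problem.

\subsection{The enemies}
We study an extremal counterexample. It might resemble one of the following.

The first enemy is a family of tubes that cluster into thin planks. We measure clustering with a weight that treats the two widths of a plank differently. We show that eccentric planks are irrelevant for a whole interval of such weights, and that the weight at one end of this interval is compatible with passing to a small ball.

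The second enemy is a family that is not sticky, such as the $SL_2$ example of \cite{KZ}. To exclude it we let the dimension of the family of lines vary, and we work at a value where the best exponent is touched from below with slope strictly between $0$ and $1$. At this value every extremal example is sticky.

A sticky example turns out to be plany and grainy. Its planes either rotate slowly, or vary irregularly as in the Heisenberg group, or vary linearly as they do for the lines in $SL_2$. We kill these three cases in Section \ref{killSec}.

The reduction to the sticky case by way of small balls, and the use of radial projections to analyze that case, are due to Wang and Zahl \cite{WZ1,WZ2}, who were carrying out a program of Katz and Tao. Asymmetric plank weights, variation of a critical exponent, and an entropy analysis of the identity \eqref{twoFrames} all appear in \cite{OAI}, where the Wang--Zahl theorem is an input. We use no result from these papers.

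\subsection{Notation and epsilon management}
We write $|X|$ for Lebesgue measure and $\#X$ for cardinality, and $A\lesssim B$ if $A\leq CB$ with $C$ independent of $\delta$. Instead of tracking refinements and powers $\delta^\eps$, we work in Sections \ref{entropySec}--\ref{killSec} with an infinitesimal $\delta$. All pigeonholing is then contained in Lemmas \ref{basicLem} and \ref{uniformLem}. Subscripts on coordinates denote rounding, and the components of $v$ are written $v^y,v^z$.

\section{Entropy at an infinitesimal scale}\label{entropySec}
\subsection{Objects and their entropy}
Let ${}^*\NN$ be an ultrapower of $(\NN,+,\cdot)$ by a non-principal ultrafilter on $\NN$. Its elements will be called \emph{objects}. Rational numbers, tuples, and finite sets can be coded by natural numbers, so a sequence of such things defines an object. Coordinates and finite sets will be objects of this kind, while exponents such as $s,r,u$ are ordinary real numbers. We use two standard facts. First-order statements transfer between $\NN$ and ${}^*\NN$. Moreover, a countable family of first-order conditions has a solution whenever each finite subfamily does (\emph{saturation}). Real exponents in such conditions are approximated by rationals.

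A \emph{base} is a countable set of objects containing a distinguished infinitesimal $\delta=2^{-N}$. A set is \emph{definable} if it is given by a first-order formula with parameters in the base. For a finite set $X$, let $\|X\|$ be the standard part of $\log\#X/\log(1/\delta)$. Define
\[
H(a)=\inf\{\|X\|\colon X\text{ is finite and definable},\ a\in X\}.
\]
We write $H(a|b)$ for the same quantity \emph{over $b$}, meaning with $b$ added to the base. This is Hrushovski's coarse pseudofinite dimension \cite{H}; see also \cite{BB}. All coordinates below have numerator and denominator at most $\delta^{-O(1)}$, so their entropies are finite.

We call $a'$ a \emph{copy} of $a$ over $b$ if $a$ and $a'$ satisfy the same formulas over $b$. Entropies computed from $(a,b)$ and from $(a',b)$ then agree.

\begin{lem}\label{basicLem}
\begin{enumerate}
\item[(i)] $H(a|b)\leq H(a)$ and $H(a,b)=H(a)+H(b|a)$.
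\item[(ii)] Given $a,b,c$, there is a copy $a'$ of $a$ over $b$ with $H(a'|b,c)=H(a|b)$.
\item[(iii)] Every non-empty finite definable set $X$ has a \emph{generic} element, i.e.~one with $H(a)=\|X\|$.
\end{enumerate}
\end{lem}
\begin{proof}
The first inequality is immediate. Suppose that $a\in X$ and $b\in Y_a$, where $(Y_{a'})$ is a definable family and $\#Y_a\leq\delta^{-h}$. Then $(a,b)$ lies in $\{(a',b')\colon a'\in X,\ b'\in Y_{a'},\ \#Y_{a'}\leq\delta^{-h}\}$, which has at most $\delta^{-h}\#X$ elements. Conversely, if $(a,b)\in Z$ and $h<H(b|a)$, then the fiber of $Z$ above $a$ has at least $\delta^{-h}$ elements, and at most $\delta^h\#Z$ fibers are this large. This proves (i).

A set with $\|X\|\geq h$ is not covered by finitely many sets with $\|Z\|<h$, and there are only countably many definable sets. Hence (ii) and (iii) follow from saturation.
\end{proof}

By (i), the mutual information $I(a;b|c)=H(a|c)-H(a|b,c)$ is symmetric and non-negative, and it obeys the usual chain rule. We say that $a$ and $b$ are \emph{independent} if $I(a;b)=0$, and that $b$ \emph{determines} $a$ if $H(a|b)=0$. Two objects are \emph{equivalent} if each determines the other. An \emph{independent copy} of $a$ over $b$ is a copy as in (ii), where $c$ lists all the objects introduced so far. Anything determined both by $a$ and by such a copy is determined by $b$.

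\subsection{Precision}
The \emph{valuation} $\nu(x)$ of a number or vector is the standard part of $\log|x|/\log\delta$. The numbers with $\nu\geq0$ form a ring $\OO$, and we call $x$ a \emph{unit} if $\nu(x)=0$. We write $x\equiv_r x'$ if $\nu(x-x')\geq r$.

By $\delta^r$ we mean a power of two of valuation $r$. It has entropy zero, so it can be added to the base at no cost. We write $x_r$ or $[x]_r$ for $x$ rounded down, coordinate by coordinate, to a multiple of $\delta^r$. If $x\equiv_r x'$ then $x_r$ and $x'_r$ are equivalent. If $x\in\OO$ then $H(x_0)=0$ and $H(x_{r'}|x_r)\leq r'-r$ for $r\leq r'$. We say that $x\in\OO^k$ is \emph{$q$-Frostman up to $u$} if $H(x_j)\geq qj$ for $0\leq j\leq u$.

\begin{lem}\label{uniformLem}
Let $X\subset\delta\ZZ^k\cap[0,1]^k$ be definable, and let $x\in X$ satisfy $H(x_j)\geq qj-\Delta$ for $0\leq j\leq1$. For each $\eta>0$ there is a set $X'\subset X$ with $\#X'\geq\delta^{\eta-H(x)}$ such that every ball of radius $\rho\geq\delta$ contains at most $\delta^{-\Delta-\eta}\rho^q\#X'$ of its points.
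\end{lem}
\begin{proof}
Let $\eta'$ be much smaller than $\eta$, and let $j$ run over a finite $\eta'$-net of $[0,1]$. For each $j$ there is a formula $\varphi_j(\xi,\xi')$, true of $(x,x_j)$, that has at most $\delta^{-H(x|x_j)-\eta'}$ solutions $\xi$ for every $\xi'$. Let $X'$ be the set of $\xi\in X$ that satisfy every $\varphi_j(\xi,\xi_j)$. This set is definable and contains $x$, so $\|X'\|\geq H(x)$. Each dyadic $\delta^j$-cube therefore contains at most a $\delta^{H(x_j)-2\eta'}$ fraction of $X'$.
\end{proof}

\section{Points and lines in the plane}
\subsection{The Furstenberg estimate}
For $0<\sigma\leq1$ and $q>0$, define
\[
\phi(\sigma,q)=\min\big(q,\ (q+\sigma)/2,\ 1\big).
\]
A $(\delta,q,K)$-set is a non-empty $\delta$-separated set with at most a $K\rho^q$ fraction of its points in any ball of radius $\rho\geq\delta$. The following is the dual form of \cite[Theorem 4.1]{RW}.

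\begin{thm}[Ren--Wang]\label{RWThm}
Let $0<\sigma\leq 1$, $0<q\leq2$, and $\eps>0$. There is $\eta>0$ so that the following holds for all small $\delta$. Let $\lines\subset[0,2]^2$ be a $(\delta,q,\delta^{-\eta})$-set, and let $E\subset\RR^2$ be finite. Suppose that for each $(a,v)\in\lines$ there is a $(\delta,\sigma,\delta^{-\eta})$-set of at least $M$ numbers $t\in[0,1]$ for which $(t,a+tv)$ is within $2\delta$ of $E$. Then $\#E\geq\delta^{\eps-\phi(\sigma,q)}M$.
\end{thm}

\begin{lem}\label{planarLem}
Let $a,v,t\in\OO$, and put $\ell=(a,v)$ and $p=(t,a+tv)$. Suppose that $H(t_j|\ell_L)\geq\sigma j$ for $0\leq j\leq L$. Then for every $q>0$,
\[
I(\ell_L;p_L)\geq\phi(\sigma,q)L+\min_{0\leq j\leq L}\big(H(\ell_j)-qj\big).
\]
\end{lem}
\begin{proof}
We may assume that $q\leq2$ and, replacing $\delta$ by $\delta^L$, that $L=1$. Integer parts have entropy zero, so after an affine change of variables and rounding we may assume that $a,v,t\in\delta\ZZ\cap[0,1]$. Call the minimum $-\Delta$.

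Fix $\eta>0$ and a definable set $E\ni p_1$ with $\|E\|\leq H(p_1)+\eta$. By Lemma \ref{uniformLem} over $\ell$, the line $\ell$ passes within $2\delta$ of $E$ at a $(\delta,\sigma,\delta^{-\eta})$-set of at least $M=\delta^{\eta-H(t|\ell)}$ times. This is a definable property of $\ell$. By Lemma \ref{uniformLem} again, there is a $(\delta,q,K)$-set $\lines$ of lines with this property, where $K=\lceil\delta^{-\Delta-\eta}\rceil$.

Average $K$ independent random translates of the uniform measure on $\lines$, by vectors in $\delta\ZZ^2\cap[0,1]^2$. Each translate contributes at most $\rho^q$ to a given $\rho$-ball, and the expected total is $O(\rho^2)$. By Chernoff's inequality, we can choose the translates so that every $\rho$-ball has mass $O(\rho^q|\log\delta|)$. Dyadic pigeonholing then gives a $(\delta,q,\delta^{-\eta})$-set inside their union. Translating the lines shears the plane, so Theorem \ref{RWThm} applies to a union of $K$ sheared copies of $E$. Letting $\eta\to0$ we obtain $H(p_1)+\Delta\geq\phi(\sigma,q)+H(t|\ell)$. This is the claim, because $I(\ell;p_1)=H(p_1)-H(t|\ell)$.
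\end{proof}

The second part of the next corollary is a form of the $ABC$ sum-product theorem of \cite{OS1}.

\begin{cor}\label{projCor}
Let $a,v,t\in\OO$ and $y=a+tv$, with $t$ $\sigma$-Frostman up to $u$. Let $T$ determine $t_u$ and be independent of $(a,v)_u$. Let $q>0$.
\begin{enumerate}
\item[(i)] If $(a,v)$ is $q$-Frostman up to $u$, then $H(y_j|T)\geq\phi(\sigma,q)j$ for $j\leq u$.
\item[(ii)] If $v$ is $q$-Frostman up to $u$, if $q+\sigma\geq1$, and if $v_u$ is independent of $(y_u,T)$, then $H(y_j|T)=j$ for $j\leq u$.
\end{enumerate}
\end{cor}
\begin{proof}
By independence, $I(\ell_j;p_j)=H(y_j|t_j)=H(y_j|T)$, which gives (i). For (ii), let $d=\inf_{0<j\leq u}H(y_j|T)/j$. Then $H(\ell_j)=H(y_j,v_j|T)\geq(d+q)j$. By (i) we have $d\geq\phi(\sigma,d+q)$, and this forces $d\geq\min(q+\sigma,1)=1$.
\end{proof}

\subsection{Lines through two points}
In this subsection a line $\Lambda=(m,c)\in\OO^2$ is the graph $z=my+c$.

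\begin{lem}\label{fixedLineLem}
Let $q,j>0$, and let $v\in\OO^2$ be $q$-Frostman up to $j$. If $v^z\equiv_j mv^y+c$ and $v_j$ is independent of $\Lambda_j$, then $H(\Lambda_j)=0$.
\end{lem}
\begin{proof}
Let $v'$ be an independent copy of $v_j$ over $\Lambda_j$. Then $v_j,v',\Lambda_j$ are mutually independent, so $v_j-v'$ is a unit. The pair $(v_j,v')$ thus determines $\Lambda_j$ while being independent of it.
\end{proof}

The next lemma is a version of the continuum Beck theorem of Orponen, Shmerkin, and Wang \cite{OSW}, and the proof is their bootstrapping argument.

\begin{lem}\label{beckLem}
Let $v,v'\in\OO^2$ be independent and $q$-Frostman up to $u$, where $q,u>0$. Suppose that the line through them is $\Lambda=(m,c)\in\OO^2$. Then either $H(\Lambda_j)=0$ for some $0<j\leq u$, or $m$ is $\min(q,1)$-Frostman up to $u$.
\end{lem}
\begin{proof}
Suppose that $H(\Lambda_j)>0$ for all $j>0$. Then $H(m_j|v)=H(\Lambda_j|v)>0$, since otherwise $\Lambda_j$ would be independent of $v'$, contrary to Lemma \ref{fixedLineLem}. Let $\Lambda^*$ be an independent copy of $\Lambda$ over $v$. The slopes of $\Lambda$ and $\Lambda^*$ differ by a unit, so $(\Lambda_j,\Lambda_j^*)$ determines $v_j$. Hence $2I(\Lambda_j;v)\geq I(\Lambda_j,\Lambda^*_j;v)\geq qj$. Since $v$ and $v'$ are independent, we also have
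\begin{equation}\label{swapPoints}
I(\Lambda_j;v)\leq I(\Lambda_j;v|v')\leq H(\Lambda_j|v').
\end{equation}
The same statements hold with $v$ and $v'$ interchanged. Therefore
\[
\sigma=\inf_{0<j\leq u}j^{-1}\min\big(H(m_j|v),H(m_j|v')\big)\geq q/2.
\]
Now apply Lemma \ref{planarLem} to the line $(v^z,-v^y)$ at time $m$. The corresponding point is $\Lambda$, so $I(\Lambda_j;v)\geq\phi(\sigma,q)j$. By \eqref{swapPoints} and symmetry, $\sigma\geq\phi(\sigma,q)$. This implies $\sigma\geq\min(q,1)$.
\end{proof}

\section{The structure of extremal configurations}
Fix $0<s\leq1$ for the rest of the paper.

\subsection{The critical exponent}
\begin{defn}
A \emph{configuration of depth $L$} consists of a base, a line $\ell=(a,v)\in\OO^2\times\OO^2$, and a time $t\in\OO$ such that
\begin{equation}\label{diffuseTime}
H(t_{u'}|t_u,\ell_L)\geq s(u'-u)\qquad\text{for }0\leq u\leq u'\leq L.
\end{equation}
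We write $x=(y,z)=a+tv$ and $p=(t,x)$, and we define
\[
J=I(\ell_L;p_L)=H(p_L)-H(t_L|\ell_L).
\]
\end{defn}
Replacing $\delta$ by $\delta^L$ turns depth $L$ into depth $1$ and divides all entropies by $L$. At depth $1$ we may assume that $\ell=\ell_1$ and $t=t_1$.

A \emph{frame} of type $(r,h)$ is a $2\times2$ matrix $g$ whose singular values have valuations $r$ and $r+h$, where $r,h\geq0$. The associated \emph{plank} is
\[
W=\big(g,\ [g^{-1}a]_0,\ [g^{-1}v]_0\big).
\]
It represents a $\delta^{r+h}\times\delta^r\times1$ prism containing $\ell$. Rescaling this prism to unit size turns $\ell$ into
\[
\ell^W=\big(g^{-1}a-[g^{-1}a]_0,\ g^{-1}v-[g^{-1}v]_0\big).
\]
We write $p^W$ for the point of $\ell^W$ at time $t$. If $g=\delta^r\mathrm{Id}$, then $W$ is equivalent to $\ell_r$, and we write $\ell^{(r)}$ and $p^{(r)}=(t,x^{(r)})$.

After possibly interchanging $y$ and $z$, every plank with $r+h\leq 1$ determines a \emph{standard} plank of the same type. This is one with
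\[
g^{-1}(y,z)=\big(y/\rho,\ (z+ny)/\rho'\big),\qquad |n|\leq1,\quad \delta\leq\rho'\leq\rho\leq1,
\]
where $\rho,\rho'$ are powers of two. We call $n$ its slope. It is equivalent to the tuple consisting of $n$, $\ell_r$, $[a^z+na^y]_{r+h}$, and $[v^z+nv^y]_{r+h}$.

Given parameters $0\leq\gamma\leq Q/2$, define the weight of a plank and the \emph{potential} of a configuration by
\[
w(W)=Qr+\gamma h,\qquad P=\inf\{H(W)-w(W)\colon r+h\leq L\}.
\]
Let $\Phi(Q,\gamma)$ be the infimum of $J-P$ over all configurations of depth $1$. Then every configuration of depth $L$ satisfies
\begin{equation}\label{critical}
J\geq P+\Phi(Q,\gamma)L.
\end{equation}
We call it \emph{extremal} if equality holds. The function $\Phi$ is Lipschitz in $(Q,\gamma)$ and non-decreasing in $\gamma$. Testing with the planks $\ell_0$ and $\ell_1$ shows that $\Phi(Q,\gamma)\geq\max(0,Q-4)$. Our goal is the following.

\begin{prop}\label{mainProp}
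$\Phi(2,s)\geq1+s$.
\end{prop}

\begin{lem}[Rescaling]\label{rescaleLem}
Let $(\ell,t)$ have depth $1$, let $W$ have type $(r,h)$, and let $0\leq L\leq1-r-h$. Suppose that $D$ determines $W$ and that $I(D;t|\ell)=0$. Then $(\ell^W,t)$ is a configuration of depth $L$ over $D$, with potential at least $P+w(W)-H(D)$. In particular,
\[
I(\ell^W_L;p^W_L|D)\geq P+\Phi(Q,\gamma)L+w(W)-H(D).
\]
\end{lem}
\begin{proof}
Condition \eqref{diffuseTime} is inherited because $I(D;t|\ell)=0$. Let $W'$ be a plank of $\ell^W$ with frame $g'$. Then $(D,W')$ determines the plank $W''$ of $\ell$ with frame $gg'$. Under products of frames, $2r+h$ is additive and $h$ is subadditive. Since $w=\frac Q2(2r+h)-(\frac Q2-\gamma)h$, we have $w(W'')\geq w(W)+w(W')$. Thus $H(D)+H(W'|D)\geq P+w(W)+w(W')$.
\end{proof}

\begin{lem}[Compactness]\label{compactLem}
Consider a sequence of configurations of depth $1$ along which $J$, $P$, and $I(\ell_1;t_1)$ converge to $\bar J$, $\bar P$, and $\bar I$. Then there is a configuration with $J\leq\bar J$, $P\geq\bar P$, and $I(\ell_1;t_1)\leq\bar I$. In particular, extremal configurations exist.
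\end{lem}
\begin{proof}
Pass to a subsequence along which $H(p_1)$, $H(t_1)$, and $H(t_1|\ell_1)$ converge, say to $h_p$, $h_t$, and $h$. In the $k$-th configuration, choose definable sets $E\ni p_1$ and $F\ni t_1$ that realize $H(p_1)$ and $H(t_1)$ to within $1/k$. Replacing the base by $\{\delta,E,F\}$ can only increase entropies.

Consider the following conditions on $(\delta,E,F,\ell,t)$, where entropy is taken over $\{\delta,E,F\}$:
\begin{itemize}
\item $\delta$ is an infinitesimal power of two, and $\ell,t$ have coordinates in $\OO\cap\delta\ZZ$;
\item $p_1\in E$, $t_1\in F$, $\|E\|\leq h_p$, and $\|F\|\leq h_t$;
\item $H(t_1|\ell_1)\geq h$, and \eqref{diffuseTime} holds for rational $u,u'$;
\item $H(W)\geq w(W)+\bar P$ for every standard plank $W$.
\end{itemize}
Each is a countable family of first-order conditions. For example, the last says that for each formula $\varphi$ and each rational $\eta>0$, whenever a standard plank satisfies $\varphi$, the formula has at least $\delta^{\eta-\bar P}\rho^{\gamma-Q}(\rho')^{-\gamma}$ solutions. Any finitely many of these conditions hold for the $k$-th configuration when $k$ is large. Saturation gives the desired configuration.
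\end{proof}

\subsection{Choosing the parameters}
From now until the end of Section \ref{killSec}, suppose that Proposition \ref{mainProp} is false. Write $\Phi(Q)=\Phi(Q,\min(s,Q/2))$. Choose a smooth function $\psi$ on $[0,6]$ with
\[
0<\psi'<1,\qquad\psi(Q)\leq s+\min(Q-1,1),\qquad\psi(2)>\Phi(2).
\]
For instance, $\psi(Q)=s-\eta\log(e^{(1-Q)/\eta}+e^{-1/\eta})$ works if $\eta$ is small. The function $\Phi-\psi$ is non-negative at $0$ and at $6$, so it has a negative minimum at an interior point $Q$. Fix this $Q$, and set
\[
\Phi=\Phi(Q),\quad\beta=Q-\Phi,\quad c=\psi'(Q),\quad\gamma_0=\min(s,Q/2),\quad\gamma_*=\max(0,\Phi-1).
\]
Then $0<c<1$, and
\begin{gather}
\Phi<1+s,\qquad\beta>1-s,\label{badRange}\\
\Phi(Q+\theta)\geq\Phi+c\theta-O(\theta^2)\qquad\text{for small }\theta\text{ of either sign}.\label{touch}
\end{gather}
Since $\Phi<\min(Q,1+s)$ and $Q>0$, we have $\gamma_*<\gamma_0$.

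\subsection{Eccentric planks are light}
For $\gamma_*<\gamma\leq\gamma_0$, define
\[
e(\gamma)=\gamma+\phi(s,Q-\gamma)-\Phi=\min\Big(Q,\ \frac{Q+s+\gamma}{2},\ 1+\gamma\Big)-\Phi.
\]
This function is non-decreasing, and it is positive by \eqref{badRange}.

\begin{lem}\label{plankLem}
Let $\gamma_*<\gamma\leq\gamma_0$, and let $(\ell,t)$ be extremal of depth $1$ for $(Q,\gamma)$. Then every plank $W$ of type $(r,h)$ with $r+h\leq1$ satisfies
\[
H(W)-w(W)-P\geq e(\gamma)h.
\]
\end{lem}
\begin{proof}
Write $\Phi'=\Phi(Q,\gamma)\leq\Phi$, and write $p$ for $p_1$. We may assume that $W$ is standard, with slope $n$. Replacing it by an independent copy over $\ell$, we may also assume that $I(W;t|\ell)=0$. Then
\[
P+\Phi'=I(\ell;p)=I(\ell;p|W)+I(W;p).
\]
Put $L=1-r-h$ and $q=Q-\gamma$. It suffices to add the following two inequalities:
\begin{align}
I(\ell;p|W)&\geq\Phi'L+\phi(s,q)h+P+w(W)-H(W),\label{inside}\\
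I(W;p)&\geq P+\Phi'r+\gamma h.\label{outside}
\end{align}

\emph{Proof of \eqref{inside}.} Let $(\tilde a,\tilde v)$ be the first components of $\ell^W$. The point $(t,\tilde a+t\tilde v)$ is determined by $(p,W)$ to precision $L+h$. Over $(W,p^W_L)$, consider the planar line and time
\[
\lambda=\big(\delta^{-L}(\tilde a+t_L\tilde v-[\tilde a+t_L\tilde v]_L),\ \tilde v\big),\qquad\delta^{-L}(t-t_L).
\]
By \eqref{diffuseTime} and Lemma \ref{planarLem} at depth $h$, there is $j\leq h$ with
\[
I(\ell;p|W,p^W_L)\geq\phi(s,q)h+H(\lambda_j|W,p^W_L)-qj.
\]
Let $W^*$ be the plank of type $(r+j,h-j)$ with slope $n$, so that $w(W^*)=w(W)+qj$. The tuple $(W,p^W_L,\lambda_j)$ determines $W^*$ and $p^{W^*}_L$. Since $\lambda_j$ is determined by $(\ell,W,p^W_L)$, Lemma \ref{rescaleLem} gives
\begin{align*}
I(\ell;p^W_L|W)+H(\lambda_j|W,p_L^W)&=I(\ell;p^W_L,\lambda_j|W)\\
&\geq H(W^*|W)+I(\ell;p_L^{W^*}|W,W^*)\\
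&\geq P+\Phi'L+w(W)+qj-H(W).
\end{align*}
Adding the last two displays gives \eqref{inside}.

\emph{Proof of \eqref{outside}.} Let $(\ell',W')$ be an independent copy of $(\ell,W)$ over $p$. By extremality and Lemma \ref{rescaleLem},
\[
H(v_j|p)=H(\ell_j|p)=H(\ell_j)-J+I(\ell;p|\ell_j)\geq(Q-\Phi')j>0\qquad(0<j\leq1).
\]
Hence $\Delta=v'-v$ is a unit. Put $b=v^z+nv^y$, define $b'$ likewise from $(\ell',W')$, and let
\[
k=\min\big(h,\ \nu(n-n'),\ \nu(b-b')\big).
\]
Thus the two planks are tangent to precision $k$, and $p$ determines $(n,b)_k$.

Let $W^0$ be the plank of $\ell$ of type $(0,k)$ with slope $n_k$, and let $S=(W^0,p^{W^0}_r)$. Since $a^z+na^y=z+ny-tb$, the plank $W^0$ is determined by each of $W$, $W'$, and $p$. So $p$ determines $S$. The tuple $(\ell',W',t_r)$ also determines $S$, because the rescaling of $\ell'$ by $W^0$ has coordinates in $\OO$ and passes through $p^{W^0}$ to precision $1-k\geq r$. Finally, $W$ determines $\ell^{W^0}_r$, because $k\leq h$. By Lemma \ref{rescaleLem},
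\begin{equation}\label{tangentPart}
I(W;S)\geq H(W^0)+I(\ell_r^{W^0};p_r^{W^0}|W^0)\geq P+\Phi'r+\gamma k.
\end{equation}
If $k=h$ we are done, so suppose that $k<h$. Put
\[
\alpha=\Delta^z+n\Delta^y=(v')^z+n(v')^y-b,\qquad\alpha'=\Delta^z+n'\Delta^y.
\]
Suppose that both had valuation greater than $k$. Then $\Delta^y$ would be a unit, so $\nu(n-n')>k$. Also $b'-b=\alpha+(n'-n)(v')^y$ would have valuation greater than $k$. This contradicts the definition of $k$. Since $I(W;p)=I(W';p)$, we may interchange the two copies and assume that $\nu(\alpha)\leq k$.

Both lines pass through $p$, so
\[
(a')^z+n(a')^y-(a^z+na^y)+t\alpha\equiv_10.
\]
It follows that $(W,\ell')$ determines $t_{r+h-k}$. Since $W$ is independent of $(\ell',W')$ over $p$,
\[
I(W;p|S)\geq I(W;p|S,\ell',W')\geq H(t_{r+h-k}|t_r,\ell',W')\geq s(h-k).
\]
Add this to \eqref{tangentPart} and use $\gamma\leq s$.
\end{proof}

\begin{cor}\label{lowWeightCor}
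$\Phi(Q,\gamma_*)=\Phi$.
\end{cor}
\begin{proof}
Let $\gamma_*<\gamma\leq\gamma_0$ and $\gamma'=\min(\gamma+e(\gamma),\gamma_0)$. By Lemma \ref{plankLem}, an extremal configuration for $\gamma$ has the same potential for $\gamma'$. Thus $\Phi(Q,\gamma')\leq\Phi(Q,\gamma)$, and equality holds by monotonicity. Finitely many such steps reach $\gamma_0$. Now let $\gamma\to\gamma_*$.
\end{proof}

\subsection{Stickiness}
From now on, ``extremal'' refers to the parameters $(Q,\gamma_0)$. Given an extremal configuration of depth $1$, define
\[
G(r)=H(\ell_r)-Qr-P,\qquad\zeros=\{r\in[0,1]\colon G(r)=0\}.
\]
The function $G$ is continuous and non-negative. The \emph{excess} of an interval $[r,r+L]\subset[0,1]$ is
\[
G(r)+\inf J^*-\Phi L.
\]
Here the infimum is over all $t^*$ for which $(\ell,t^*)$ is a configuration of depth $1$, and $J^*$ is the value of $J$ for $(\ell^{(r)},t^*)$, at depth $L$ over $\ell_r$. An interval is \emph{tight} if it is a limit of intervals whose excesses have non-positive upper limit. By extremality, $[0,1]$ is tight.

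\begin{lem}\label{tightLem}
If $[r,r+L]$ is tight, then $\zeros$ meets both $[r,r+cL]$ and $[r+cL,r+L]$.
\end{lem}
\begin{proof}
For a plank of type $(j,h)$, the quantity $H(W)-w(W)-P$ is at least $G(j)-h$. By Lemma \ref{plankLem}, it is also at least $e(\gamma_0)h$. It is therefore at least $c_1(G(j)+h)$ for some constant $c_1>0$. Consequently, every plank $W'$ of $\ell^{(r)}$ of type $(j-r,h)$, with $j+h\leq r+L$, satisfies
\[
G(r)+H(W'|\ell_r)-w(W')\geq c_1(G(j)+h).
\]
Replacing $Q$ by $Q+\theta$, and changing $\gamma_0$ accordingly, increases $w(W')$ by at most $\theta(j-r)+|\theta|h$. Apply \eqref{critical} with these parameters and use \eqref{touch}. For small $|\theta|\leq c_1$, this shows that the excess of any interval $[r,r+L]$ is at least
\[
\min_{r\leq j\leq r+L}\big(c_1G(j)-\theta(j-r-cL)\big)-O(\theta^2).
\]
This expression is continuous in $(r,L)$. So a tight interval contains points $j(\theta)$ with
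\[
0\leq c_1G(j(\theta))\leq\theta\,(j(\theta)-r-cL)+O(\theta^2).
\]
Take limit points as $\theta\to0$ from the left and from the right.
\end{proof}

\begin{prop}[Extremal configurations are sticky]\label{stickyProp}
Every extremal configuration of depth $1$ has $P=0$ and $\zeros=[0,1]$. Moreover, $(\ell^{(r)},t)$ is extremal of depth $L$ over $\ell_r$ whenever $r+L\leq1$.
\end{prop}
\begin{proof}
\emph{Step 1: splitting.} Let $r\in\zeros\cap(0,1)$. We have
\[
P+\Phi=J\geq I(\ell_r;p_r)+I(\ell^{(r)}_{1-r};p^{(r)}_{1-r}|\ell_r).
\]
The two configurations on the right have potentials at least $P$ and $0$, respectively. By \eqref{critical}, both are extremal and have exactly these potentials. Their functions $G$ are therefore the restrictions of $G$ to $[0,r]$ and $[r,1]$.

By Lemma \ref{tightLem}, the set $\zeros$ of an extremal configuration is contained in neither $\{0\}$ nor $\{1\}$. Splitting at $\min\zeros$ or $\max\zeros$ now shows that $0,1\in\zeros$, and hence that $P=0$. If $\zeros$ has a gap, then splitting at its endpoints produces an extremal configuration with $\zeros=\{0,1\}$. It remains to exclude this case, since the last assertion then follows by splitting.

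\emph{Step 2: a small ball.} Suppose that $\zeros=\{0,1\}$, and let $u>0$ be small. Define the \emph{localization at $u$} by
\begin{equation}\label{localize}
\hat t=\delta^{-u}(t-t_u),\qquad\hat x=\delta^{-u}(x-x_u),\qquad\hat a=\hat x-\hat tv=\delta^{-u}(a+t_uv-x_u).
\end{equation}
Over $p_u$, the line $(\hat a,v)$ and the time $\hat t$ form a configuration of depth $1-u$. Its value of $J$ is at most $I(\ell;p_1|p_u)=\Phi-I(\ell;p_u)$. Let $0<\eta\leq u$. By Corollary \ref{lowWeightCor}, it has a plank $\hat W$ of type $(r,h)$, with $r+h\leq1-u$, such that
\begin{equation}\label{heavyPlank}
I(\ell;p_u)+H(\hat W|p_u)\leq\Phi u+Qr+\gamma_*h+\eta.
\end{equation}
If $\gamma_*=0$ we can take $h=0$. Thus $(\gamma_*+1)h=\Phi h$ in all cases.

The pair $(p_u,\hat W)$ determines the plank of $\ell$ with the same frame, so $3u+H(\hat W|p_u)\geq Qr+\gamma_0h$. Together with \eqref{heavyPlank}, this gives $h\leq6u/(\gamma_0-\gamma_*)$. If $u$ is small enough, then $L=u+h$ lies in $[u,1/2]$.

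\emph{Step 3: changing the time.} Let $t^*=t_u+\delta^u\xi$, where $\xi$ is generic in $\delta\ZZ\cap[0,1)$ over everything so far. Then $(\ell,t^*)$ is a configuration. Let $p^*$ be the point of $\ell^{(r)}$ at time $t^*$. The tuple $(p_u,t^*,\hat W)$ determines $\ell_r$. It also locates
\[
a+t^*v=x_u+\delta^u(\hat a+\xi v)
\]
within a rectangle of dimensions $\delta^{r+u}\times\delta^{r+L}$. Hence $H(\ell_r,p^*_L|p_u,t^*)\leq H(\hat W|p_u)+h$. Since $I(\ell;t^*|p_u)=0$, we obtain from \eqref{heavyPlank} that
\[
H(\ell_r)+J^*\leq I(\ell;\ell_r,p_L^*)\leq I(\ell;p_u)+H(\hat W|p_u)+h\leq Qr+\Phi L+\eta.
\]
So $[r,r+L]$ has excess at most $\eta$. Letting $\eta\to0$, we find a tight interval whose length lies in $[u,1/2]$. Since $\zeros=\{0,1\}$ and $0<c<1$, Lemma \ref{tightLem} forces this interval to contain both $0$ and $1$. This is impossible.
\end{proof}

\begin{cor}\label{independentCor}
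There is an extremal configuration of depth $1$ in which $t$ is independent of $\ell$. It satisfies
\begin{equation}\label{stickyRates}
H(v_j,x_k|t)=\beta j+\Phi k\qquad(0\leq j\leq k\leq1).
\end{equation}
\end{cor}
\begin{proof}
Split an extremal configuration into $m$ extremal pieces of depth $L=1/m$. Since
\[
\sum_{i<m}I(\ell_{(i+1)L};t_L|\ell_{iL})\leq H(t_L)\leq L,
\]
one piece has $I(\ell_1;t_1)\leq L$ after it is normalized to depth $1$. Let $m\to\infty$ and apply Lemma \ref{compactLem}.

In the resulting configuration, independence shows that the piece corresponding to $[j,k]$ has $J=H(x_k|\ell_j,t)$. By Proposition \ref{stickyProp} this equals $\Phi(k-j)$, and $H(\ell_j|t)=Qj$. Given $t$, the object $\ell_j$ is equivalent to $(v_j,x_j)$, so \eqref{stickyRates} follows.
\end{proof}

\subsection{Planiness and graininess}
Fix the configuration from Corollary \ref{independentCor}, and consider its localization \eqref{localize} at some $u\leq1/2$. Over $p_u$, the time $t$ is still independent of $\ell$, and $\hat t$ is $s$-Frostman up to $u$. By \eqref{stickyRates},
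\begin{equation}\label{localRates}
H(v_j,\hat x_k|t,p_u)=\beta j+\Phi k\qquad\text{for all }j,k\leq u.
\end{equation}
In particular, over $p_u$, the direction $v$ is $\beta$-Frostman up to $u$, and $v_u$ is independent of $(\hat x_u,t)$.

\begin{lem}[Planiness]\label{planyLem}
After possibly interchanging $y$ and $z$, there are $0<u\leq1/4$ and $n,b\in\OO$ such that $v^z+nv^y\equiv_{2u}b$, and such that $p_j$ determines $(n,b)_j$ for every $j\leq2u$.
\end{lem}
\begin{proof}
Localize at $1/2$, work over $p_{1/2}$, and round $v$ and $\hat x$ to precision $1/2$. Let $v',v''$ be successive independent copies of $v$ over $(\hat x,t)$. Then $v$, $v'$, $v''$, and $(\hat x,t)$ are mutually independent. Put $\hat a'=\hat x-\hat tv'$ and $\hat a''=\hat x-\hat tv''$. We may assume that the line $\Lambda$ through $v$ and $v'$ has slope $m\in\OO$. Let $\pi(y,z)=z-my$, so that $\pi(v-v')=0$.

Let $0<j\leq1/2$. We have $\hat a'\equiv_j\hat a+\hat t(v-v')$, where $v-v'$ is a unit and $t$ is independent of $(\hat a_j,v,v')$. Thus
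\begin{align*}
\Phi j=H(\hat a_j'|v')&\geq H([\pi\hat a']_j|v,v')+H(\hat a_j'|\hat a_j,v,v')\\
&\geq H([\pi\hat x]_j|t,v,v')+sj.
\end{align*}
Since $\Phi<1+s$, we conclude that
\begin{equation}\label{smallProjection}
H([\pi\hat x]_j|t,v,v')<j.
\end{equation}

Put $q=\min(\beta,1)$, and suppose that $m$ were $q$-Frostman up to $1/2$. By Corollary \ref{projCor}(i), $\pi v''$ would be $q$-Frostman up to $1/2$ over $(v,v')$. We have $q+s\geq1$ by \eqref{badRange}. So Corollary \ref{projCor}(ii), applied over $(v,v')$ to $\pi\hat x=\pi\hat a''+\hat t\,\pi v''$, would contradict \eqref{smallProjection}.

By Lemma \ref{beckLem}, there is therefore $0<u\leq1/4$ such that $p_{1/2}$ determines $\Lambda_{2u}$. Write $\Lambda_{2u}=(-n,b)$, and return to the original base. For $j\leq2u$, \eqref{localRates} gives $H(v_j|p_{1/2})=\beta j=H(v_j|p_j)$. Hence $v_j$ is independent of $\Lambda_j$ over $p_j$. Apply Lemma \ref{fixedLineLem} over $p_j$.
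\end{proof}

Set $d=\Phi-1$, so that $d<\gamma_0\leq s$.

\begin{lem}[Graininess]\label{grainLem}
There are a base, a line $\ell$, and $t,n\in\OO$ for which the following hold, where $b=v^z+nv^y$ and $\zeta=z+ny$, and all precisions lie in $[0,1]$.
\begin{itemize}
\item[(P1)] $t$ is independent of $\ell$ and satisfies \eqref{diffuseTime}, and $t_j$ determines $n_j$. Also $n=n_1$.
\item[(P2)] $H(v_i,y_j,\zeta_k|t)=\beta i+j+dk$ whenever $i\leq\min(j,k)$.
\item[(P3)] $(t,y_j,\zeta_j)$ determines $b_j$.
\item[(P4)] $H(b_j,\zeta_j|t)\geq\gamma_0j$ for all sufficiently small $j$.
\end{itemize}
\end{lem}
\begin{proof}
Take $u,n,b$ from Lemma \ref{planyLem}, localize at $u$, and work over $p_u$. Put $\hat\zeta=\hat z+n\hat y$ and $f=[\hat a^z+n\hat a^y]_u$. Then $\hat\zeta\equiv_uf+\hat tb$. So $f$ is determined by $\ell$, and given $t$ it is equivalent to $\hat\zeta_u$.

It follows that over $f$, the time $t$ is still independent of $\ell$, and $v_u$ is still independent of $(\hat x_u,t)$. Moreover $H(v^y_j|f)=H(v_j|f)=\beta j$ for $j\leq u$. Corollary \ref{projCor}(ii) gives $H(\hat y_u|t,\hat\zeta_u)=u$. Thus, given $t$, the coordinate $\hat y_u$ has full entropy and is independent of $\hat\zeta_u$. By \eqref{localRates},
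\begin{equation}\label{grains}
H(\hat y_j,\hat\zeta_k|t,p_u,v_u)=j+dk\qquad(j,k\leq u).
\end{equation}

The required objects are $\ell^{(u)}$, $t$, and $n_u$, over the original base together with $\ell_u$, and with $\delta$ replaced by $\delta^u$. We check (P1)--(P3) before making this replacement. Property (P1) holds because $(\ell_u,t_j)$ determines $p_j$ for $j\leq u$. The tuple $(t,p_u,v_u)$ is equivalent to $(t,\ell_u)$, and it determines $x^{(u)}-\hat x$. So \eqref{grains} gives (P2) for $i=0$. By \eqref{stickyRates}, the entropy of $v_i^{(u)}$ given $(t,\ell_u,x^{(u)}_k)$ is $\beta i$ for all $i\leq k\leq u$, and this gives (P2) in general. For (P3), the tuple $(t,\ell_u,x_j^{(u)})$ determines $p_{u+j}$, and hence $(n,b)_{u+j}$. It therefore determines $\delta^{-u}(b-v^z_u-nv^y_u)$ to precision $j$, and this is the new $b_j$.

We verify (P4) in the new notation. The new configuration is extremal, so $P=0$ and $H(\ell_j)=Qj$. Let $(t',n')$ be an independent copy of $(t,n)$ over $\ell$, with corresponding $b',\zeta'$. If $n-n'$ is a unit, then $(b,\zeta,b',\zeta')_j$ and $(t,t')$ determine $\ell_j$. Hence $2H(b_j,\zeta_j|t)\geq Qj\geq2\gamma_0j$. Otherwise $H(n_j)=0$ for small $j$. In that case the plank $W$ of type $(0,j)$ and slope $n_j$ satisfies $\gamma_0j\leq H(W)=H(W|t)=H(b_j,\zeta_j|t)$.
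\end{proof}

\section{Killing the sticky example}\label{killSec}
We now show that the objects from Lemma \ref{grainLem} cannot exist. Put $u=1/3$. Let $(t',n')$ be an independent copy of $(t,n)$ over $(\ell,t_u,n_u)$. Define $y',b',\zeta'$ from the same line $\ell$, using $(t',n')$ in place of $(t,n)$. Set
\[
\tau=\delta^{-u}(t-t'),\qquad\omega=\delta^{-u}(n-n'),\qquad V=v^y.
\]
These numbers lie in $\OO$, and a direct computation gives
\begin{equation}\label{twoFrames}
y=y'+\delta^u\tau V,\qquad b=b'+\delta^u\omega V,\qquad\zeta=\zeta'+\delta^u(\tau b'+\omega y')+\delta^{2u}\tau\omega V.
\end{equation}

The pair $(t,t')$ is independent of $\ell$. Add $t'$ and $n'$ to the base. Then (P2)--(P4) remain true, and they also hold for the primed variables with no conditioning on $t$. By (P1), $\tau$ is $s$-Frostman up to $u$, and in particular it is a unit. If we add functions of $\ell$ to the base, then $t$ remains independent of $\ell$ and $\tau$ remains $s$-Frostman.

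\subsection{The planes cannot rotate slowly}
\begin{lem}\label{unitLem}
$\omega$ is a unit.
\end{lem}
\begin{proof}
Suppose not. Work over $\zeta'_u$, and consider the planar line $\lambda=(\delta^{-u}(\zeta'-\zeta'_u),b')$. Let $j>0$ be small. By \eqref{twoFrames}, the position of $\lambda$ at time $\tau$ agrees with $\delta^{-u}(\zeta-\zeta_u')$ to precision $j$. Given $t$, its entropy at this precision is $H(\zeta_{u+j}|\zeta_u,t)=dj$.

On the other hand, before conditioning on $\zeta'_u$, (P2) says that $y_j'$ is independent of $\zeta'_{u+j}$ over $\zeta'_j$. By (P3) the same is true of $b'_j$. Hence
\[
H(\lambda_j|\zeta_u')=dj+H(b_j'|\zeta'_j)=H(b'_j,\zeta'_j)\geq\gamma_0j.
\]
Corollary \ref{projCor}(i) now gives $d\geq\phi(s,\gamma_0)=\gamma_0$, which is false.
\end{proof}

\subsection{Dichotomy: Heisenberg or $SL_2$}
Add $y'_u$, $b'_u$, and $\zeta'_{2u}$ to the base, and define
\begin{gather*}
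Y'=\delta^{-u}(y'-y'_u),\qquad B'=\delta^{-u}(b'-b'_u),\qquad Z'=\delta^{-2u}(\zeta'-\zeta'_{2u}),\\
Y=Y'+\tau V,\qquad B=B'+\omega V,\qquad Z=Z'+\tau B'+\omega Y'+\tau\omega V.
\end{gather*}
Suppose that $t$ is given. By \eqref{twoFrames}, the three objects just added are together equivalent to $(y_u,b_u,\zeta_{2u})$. Moreover, $Y_j,B_j,Z_j$ are equivalent to $y_{u+j},b_{u+j},\zeta_{2u+j}$, respectively. By (P3), $V_i$ is equivalent to $v_i$ for $i\leq u$. So (P2) and (P3) give
\begin{equation}\label{finalRates}
H(V_i,Y_j,Z_k|t)=\beta i+j+dk,\qquad H(B_j|Y_j,t)=0\qquad(i,j,k\leq u).
\end{equation}
The same identities hold for $V,Y',B',Z'$ with no conditioning on $t$.

The point $A=(Y',B')_u$ is $1$-Frostman up to $u$. It is independent of $(t,V_u,Z_u)$, because
\[
H(A|t,V_u,Z_u)\geq H(Y_u|t,V_u,Z_u)=u=H(A).
\]
Let $\ell^\sharp$ be an independent copy of $\ell$ over $(t,n,V_u,Z_u)$. Write $A^\sharp,Y^\sharp,Z^\sharp$ for its versions of $A,Y',Z'$. Then $A$, $A^\sharp$, and $(t,V_u,Z_u)$ are mutually independent. Since $Z_u'$ is determined by $(t,V_u,Z_u,A)$, and $t$ is independent of $\ell$, it follows that $t$ is independent of
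\[
D=(V_u,Z'_u,A,A^\sharp).
\]

The difference $Y'-Y^\sharp$ is a unit, so the line through $A$ and $A^\sharp$ is some $(\kappa,f)\in\OO^2$. Since $\ell$ and $\ell^\sharp$ have the same $V_u$ and $Z_u$,
\[
Z^\sharp\equiv_uZ'+(Y'-Y^\sharp)(\omega+\kappa\tau).
\]
Consequently,
\begin{equation}\label{dotProduct}
H([\omega+\kappa\tau]_j|D)\leq H(Z^\sharp_j)=dj<sj\qquad(0<j\leq u).
\end{equation}
Lemma \ref{beckLem} leaves two possibilities.

\medskip
\noindent\textbf{Case 1} (Heisenberg): $\kappa$ is $1$-Frostman up to $u$. The pair $(\omega,\tau)$ is $s$-Frostman up to $u$ and independent of $D$. Apply Corollary \ref{projCor}(i) to this pair, with time $\kappa$ and $T=D$. The left side of \eqref{dotProduct} is then at least $\phi(1,s)j=sj$, a contradiction.

\medskip
\noindent\textbf{Case 2} ($SL_2$): $H(\kappa_j,f_j)=0$ for some $0<j\leq u$. Since $B'\equiv_j\kappa Y'+f$, we have
\[
(\omega-\kappa\tau)V\equiv_jB-\kappa Y-f.
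\]
By \eqref{finalRates}, the pair $(t,Y_j)$ determines the right side to precision $j$, but it does not determine $V$ to any positive precision. Therefore $\omega\equiv_j\kappa\tau$, and $\kappa$ is a unit by Lemma \ref{unitLem}. But then $\omega+\kappa\tau\equiv_j2\kappa\tau$. The left side of \eqref{dotProduct} equals $H(\tau_j|D)\geq sj$, again a contradiction.

\medskip
This proves Proposition \ref{mainProp}.

\section{Wrap-up}
\begin{proof}[Proof of Theorem \ref{mainThm}]
Suppose that the theorem fails for some $s$ and $\eps$, and take a sequence of counterexamples with $\eta,\delta\to0$. We may discard tubes at the cost of a factor $O(|\log\delta|)$ in $\sum|Y(T)|$. So we may assume that each shading has between $M$ and $2M$ cubes. After permuting coordinates, we may also assume that each tube lies within $O(\delta)$ of a line $x=a+tv$ with bounded $a,v\in\delta\ZZ^2$.

The sequence defines an infinitesimal $\delta$ and a finite family of lines and shadings, which we take as the base. Choose $T\in\tubes$ generic, and let $\ell$ be its line. Choose a cube $\mathbf q$ of $Y(T)$ that is generic over $T$, and let $t$ be the time coordinate of its lower corner. Then $\mathbf q$ is equivalent to $p_1$. By the Wolff axioms, $T$ is equivalent to $\ell$. Let $m=H(t|\ell)$, which is the exponent of $M$.

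We check \eqref{diffuseTime}. Let $m(u)$ be the exponent of the number of cubes of $Y(T)$ within distance $C\delta^u$ of $\mathbf q$, where $C$ is a large constant. Then $H(t|t_u,\ell)\leq m(u)$. On the other hand, for each $\eta>0$, the cubes of $Y(T)$ with at least $\delta^{\eta-m(u)}$ such neighbors occupy $O(M\delta^{m(u)-\eta})$ time intervals of length $\delta^u$. Thus $H(t_u|\ell)\leq m-m(u)$. The chain rule forces equality in both bounds. Hence $H(t_{u'}|t_u,\ell)=m(u)-m(u')$, which is at least $s(u'-u)$ by diffuseness.

Take $(Q,\gamma)=(2,s)$. If $W$ is a standard plank of type $(r,h)$, then the Wolff axioms give $H(\ell|W)\leq2-2r-sh$. So $P\geq H(\ell)-2$. By Proposition \ref{mainProp},
\[
H(\mathbf q)=J+m\geq\|\tubes\|+m-(1-s).
\]
But $\mathbf q$ belongs to the definable set of all shaded cubes, whose exponent is at most $\|\tubes\|+m-(1-s)-\eps$. This is a contradiction.
\end{proof}

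\begin{proof}[Proof of Theorem \ref{hausdorffThm}]
Suppose that $X$ is an $s$-Besicovitch set with $\dim_HX<\alpha<1+2s-3\eps$ for some $\eps>0$. Take $\eta\leq\eps$ from Theorem \ref{mainThm}. Let $\mu_e$ be the measure in direction $e$. After a translation, there is a set of directions of positive outer measure on which $\mu_e(B(0,1/10))$ is bounded below and the constant $C_{\eta/3}$ in \eqref{diffuseMeasure} is bounded above.

Cover $X$ by very small dyadic cubes whose side lengths $\delta_i$ satisfy $\sum\delta_i^\alpha\leq1$. By pigeonholing there is a scale $\delta$ with the following property. If $E$ is the union of the $\delta$-cubes in the cover, then $\mu_e(E\cap B(0,1/10))\gtrsim|\log\delta|^{-2}$ for a set of directions of outer measure $\gtrsim|\log\delta|^{-2}$. Choose $\gtrsim|\log\delta|^{-2}\delta^{-2}$ of these directions that are $C\delta$-separated. The corresponding tubes satisfy the Wolff axioms.

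For each tube, select cubes of $E$ that meet it, that have comparable $\mu_e$-measure, and that have total measure $\gtrsim|\log\delta|^{-3}$. Then repeatedly delete all selected cubes inside a dyadic cube $D$, of side between $\delta$ and $1$, if their remaining measure is less than $\delta^{\eta/3}\mu_e(3D)$. Each $D$ is used at most once, so this removes measure $O(\delta^{\eta/3}|\log\delta|)$. Let $Y(T)$ be what remains.

Let $x\in Y(T)$, and let $x'$ be a point of $\operatorname{supp}\mu_e$ in the same $\delta$-cube. For $20\delta\leq20r\leq R\leq1$, the deletion rule and \eqref{diffuseMeasure} give
\[
\frac{|Y(T)\cap B(x,r)|}{|Y(T)\cap B(x,R)|}\lesssim\frac{\mu_e(B(x',5r))}{\delta^{\eta/3}\mu_e(B(x',R/4))}\lesssim\delta^{-2\eta/3}(r/R)^s.
\]
So $Y(T)$ is $(s,\delta^{-\eta})$-diffuse. By \eqref{diffuseMeasure}, it contains at least $\delta^{\eta-s}$ cubes. Theorem \ref{mainThm} now gives
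\[
\delta^{3-\alpha}\geq|E|\gtrsim|\log\delta|^{-2}\delta^{2-2s+2\eps},
\]
which is impossible for small $\delta$.
\end{proof}

\appendix
\section{The lattice example}\label{sharpApp}
We show that \eqref{mainBound} is sharp, by repeating the standard lattice example (see \cite{WW}) at many scales. Fix a large integer $m$. Let $R$ be a much larger power of two, put $\delta=R^{-m}$, and define
\[
D(\sigma)=\Big\{\sum_{i=1}^md_iR^{-i}\colon d_i\in\ZZ,\ 0\leq d_i<R^\sigma\Big\}.
\]
For $x\in D(\sigma)$ and $\delta\leq r\leq1$, the number of points of $D(\sigma)$ in $B(x,r)$ is $(r/\delta)^\sigma$, up to a factor $R^{O(1)}$.

Take the lines $x=a+tv$ with $a\in D(\frac{1+s}2)^2$ and $v\in D(\frac{1-s}2)^2$, and shade them at the times $t\in D(s)$. After a dilation by a constant, the tubes lie in the unit ball. The shadings are $(s,R^{O(1)})$-diffuse.

Consider the tubes in a $\rho'\times\rho\times2$ prism, where $\rho'\leq\rho$. After possibly interchanging $y$ and $z$, the pair $(a^y,v^y)$ lies in a ball of radius $O(\rho)$. Once it is fixed, $(a^z,v^z)$ lies in a ball of radius $O(\rho')$. So the prism contains at most $R^{O(1)}\rho\rho'\delta^{-2}$ tubes. Pass to an $R\delta$-separated family of lines, and then to a random subfamily of density $R^{-O(1)}$. This leaves $R^{-O(1)}\delta^{-2}$ tubes that satisfy the Wolff axioms, with $\sum|Y(T)|\geq R^{-O(1)}\delta^{1-s}$.

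Each coordinate of $a+tv$ lies within $O(m\delta)$ of a number $\sum_{i\leq m}c_iR^{-i}$, where the $c_i$ are integers between $0$ and $2mR^{(1+s)/2}$. Thus there are $O_m(\delta^{-1-2s})$ shaded cubes, and
\[
\Big|\bigcup_{T}Y(T)\Big|\leq\delta^{1-s-O(1/m)}\sum_T|Y(T)|.
\]
Since $R^{O(1)}=\delta^{-O(1/m)}$ and $m$ is arbitrary, the exponent $1-s$ cannot be lowered.

\end{document}
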